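\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{mthm}{Main Theorem}
\newtheorem{ithm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem*{examples}{Examples}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fr}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[A Higman embedding for the Haagerup property]{Recursively presented a-T-menable groups embed into finitely presented a-T-menable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Higman's embedding theorem within the class of groups with the Haagerup property: every recursively presented group in this class is a subgroup of a finitely presented one. It follows that there is a finitely presented non-exact group with the Haagerup property, and that a single finitely presented group with the Haagerup property contains all recursively presented $C'(1/6)$--small cancellation groups. The proof shows that Higman's rope trick preserves the Haagerup property when it is performed along a coamenable retract. The main step is to encode an arbitrary recursive presentation in such a retract.
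\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A countable group is \emph{a-T-menable}, or has the \emph{Haagerup property}, if it acts properly by affine isometries on a Hilbert space \cite{Haa,Gro}. Free groups and amenable groups have this property, while no group containing an infinite Kazhdan subgroup does. By the theorem of Higson and Kasparov \cite{HK}, it implies the Baum--Connes conjecture with coefficients. We refer to \cite{CCJJV} for background.

Some of the most unusual groups with the Haagerup property are infinitely presented. Arzhantseva and Osajda \cite{AO} established the property for all finitely generated $C'(1/6)$--small cancellation groups, after Wise \cite{Wise} had treated the finitely presented ones. They extended the method to graphical presentations \cite{AO2}, and Osajda \cite{Osa} completed this program by constructing groups that have the Haagerup property and are not exact, that is, do not have Yu's property A. His construction needs infinitely many relators: a finite subpresentation defines a hyperbolic group, which is exact. One would like to know whether such phenomena persist among finitely presented groups, and hence among fundamental groups of closed manifolds.

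The standard passage to finite presentations is Higman's theorem \cite{Hig}: a finitely generated group embeds into a finitely presented group if and only if it is recursively presented. It transfers any feature inherited by overgroups, such as non-exactness. A property inherited by \emph{subgroups} has to be maintained throughout the construction. Clapham \cite{Cla} did this for solvability of the word problem, and Sapir \cite{Sap} for asphericity of $2$--complexes. Coarse embeddability into a Hilbert space is maintained automatically, since it is stable under direct products, amalgams and HNN extensions \cite{DG}.

The Haagerup property has no such stability. The group $\Z^2\rtimes SL_2(\Z)$ is an amalgam of two virtually abelian groups and is not a-T-menable. The property does survive amalgamation over finite subgroups \cite{CCJJV}, graph products \cite{AD} and wreath products \cite{CSV}, but proofs of Higman's theorem rely on HNN extensions over large non-amenable subgroups. The recent embeddings into groups with higher finiteness properties \cite{BM,OAI} do not help either, because their targets contain all finitely presented groups.

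We show that the obvious necessary conditions are nevertheless sufficient.

\begin{mthm}
Every countable recursively presented group $G$ with the Haagerup property embeds into a finitely presented group $\Gamma$ with the Haagerup property. Thus a finitely generated group is a subgroup of a finitely presented a-T-menable group if and only if it is recursively presented and a-T-menable.
\end{mthm}

Every finite subgroup of our $\Gamma$ is conjugate into $G$. If $G$ is finitely generated and has solvable word problem, then $\Gamma$ has solvable word problem too (Proposition~\ref{p:extra}).

Applying Main Theorem to a recursive version of Osajda's groups, we obtain the following. To our knowledge no such example was known.

\begin{cor}
\label{c:nonexact}
There is a finitely presented group that has the Haagerup property and is not exact.
\end{cor}

The theorem also applies to many groups at once.

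\begin{cor}
\label{c:universal}
There is a finitely presented group with the Haagerup property that contains every finitely generated group with a recursively enumerable $C'(1/6)$--presentation, every countable subgroup of $GL_2(\mathbb C)$, every countable abelian group, and every countable locally finite group.
\end{cor}

Like Higman's proof, ours ends with the ``rope trick''. Given groups $D\leqslant K$ and a homomorphism $\varphi\colon D\to G$, this is the HNN extension
\begin{equation}
\label{e:rope}
\Gamma(K,D,\varphi)=\big\langle K\times G,\ s \ \big|\ s(d,1)s^{-1}=(d,\varphi(d)),\ d\in D\big\rangle .
\end{equation}
Call $D$ a \emph{coamenable retract} of $K$ if there is a normal subgroup $K^0$ of $K$ such that $K/K^0$ is amenable and $D$ is a retract of $K^0D$. The analytic part of the paper is the following permanence result.

\begin{ithm}
\label{t:rope}
Let $K$ and $G$ be countable groups with the Haagerup property, and let $D$ be a coamenable retract of $K$. Then $\Gamma(K,D,\varphi)$ has the Haagerup property for every homomorphism $\varphi\colon D\to G$.
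\end{ithm}

The algebraic part says that coamenable retracts suffice to encode all recursive presentations. It assumes nothing analytic about $G$.

\begin{ithm}
\label{t:encode}
Let $G$ be a finitely generated recursively presented group. There are a torsion-free group $K$ with the Haagerup property, a coamenable retract $D$ of $K$, and a homomorphism $\varphi\colon D\to G$ such that $\Gamma(K,D,\varphi)$ is finitely presented.
\end{ithm}

In Section~\ref{s:machines} we express the relators of $G$ through the intersection of two free subgroups of a free-by-metabelian group, using a variant of the modular machines of Aanderaa and Cohen \cite{AC}. In Section~\ref{s:retracts} we construct the retraction and prove Theorem~\ref{t:encode}. In Section~\ref{s:Haa} we prove Theorem~\ref{t:rope}, with the help of a gluing construction of Gal \cite{Gal}, and deduce the other results. Section~\ref{s:final} describes more precisely what we take from earlier work.

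\section{Preliminaries}
\label{s:prelim}

Groups are countable and Hilbert spaces are real. We write $\Fr(X)$ for the free group on a set $X$. A group is \emph{recursively presented} if it has a presentation with a finite or enumerated generating set and a recursively enumerable set of relators. We use Britton's lemma \cite{LS} and Bass--Serre theory \cite{Ser} freely. A \emph{pinch} in an HNN extension is a subword $r^{\mp1}gr^{\pm1}$, where $r$ is a stable letter and $g$ lies in the corresponding associated subgroup.

An \emph{action} on a Hilbert space $V$ is always by affine isometries and comes with a base point $o$. Its \emph{displacement function} is $\psi(g)=\|go-o\|^2$, and the action is \emph{proper} if all the sets $\{\psi\leqslant R\}$ are finite. A kernel $\kappa$ on a set is \emph{conditionally negative definite} if on each finite subset it has the form $\|f(x)-f(y)\|^2$ for a map $f$ into a Hilbert space. A group has the Haagerup property if and only if it carries a left-invariant kernel of this kind for which $g\mapsto\kappa(1,g)$ is proper. We need the following facts from \cite[Chapter 6]{CCJJV}.
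\begin{enumerate}
\item[(H1)] The Haagerup property passes to subgroups, finite direct products and directed unions.
\item[(H2)] If a normal subgroup with amenable quotient has the Haagerup property, then so does the whole group.
\end{enumerate}

\begin{examples}
The following groups are recursively presented and have the Haagerup property.
\begin{itemize}
\item[(i)] List all pairs consisting of a finite alphabet and a program enumerating words in it. Stop each enumeration just before it first fails to be a $C'(1/6)$--presentation, if that happens, and take the direct sum of the resulting groups. The sum has the Haagerup property by \cite{Wise,AO} and (H1). It contains every finitely generated group with a recursively enumerable $C'(1/6)$--presentation.
\item[(ii)] Let $\Omega$ be the algebraic closure of $\Q(t_1,t_2,\ldots)$, which is a computable field. The group $GL_2(\Omega)$ has the Haagerup property by \cite{GHW}. It contains a copy of every countable subgroup of $GL_2(\mathbb C)$.
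\item[(iii)] The group $\bigoplus_{\mathbb N}(\Q\oplus\Q/\Z)$ contains every countable abelian group. P.~Hall's universal group, a computable direct limit of finite symmetric groups, contains every countable locally finite group. Both are amenable.
\end{itemize}
\end{examples}

\subsection{Equalizer principle}

Let a group $P$ act on $(V,o)$. For a subgroup $C$, let $V_C$ be the closed affine hull of the orbit $Co$. We call $C$ \emph{flat} if for every $R$ there is $R'$ such that each point of $Po$ within distance $R$ of $V_C$ is within distance $R'$ of $Co$. This is essentially the relative properness of \cite[Section 4]{Gal}. All our flat subgroups come from one observation.

\begin{lem}[Equalizer principle]
\label{l:equalizer}
Let $Q$ act properly on $(U,u)$, and let $\alpha,\beta\colon P\to Q$ be homomorphisms. Let $P$ act on $V=U\oplus U\oplus V'$, with base point $o=(u,u,o')$, through $\alpha$, $\beta$ and an arbitrary action on $V'$. Then $C=\{g\in P \mid \alpha(g)=\beta(g)\}$ is flat.
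\end{lem}

\begin{proof}
Points of $V_C$ have equal first and second coordinates. If $go$ is within $R$ of $V_C$, then $\|\alpha(g)u-\beta(g)u\|\leqslant\sqrt2R$, so $\alpha(g)^{-1}\beta(g)$ lies in a finite set depending only on $R$. This element determines the coset $Cg$. Hence $g=cg_i$, with $c\in C$ and $g_i$ in a finite set depending only on $R$, and $\|go-co\|=\|g_io-o\|$.
\end{proof}

\section{Machines}
\label{s:machines}

A \emph{rule} is a quadruple $r=(a_r,A_r,b_r,B_r)$, where $a_r,b_r\in\Z^4$ and $A_r,B_r$ are diagonal matrices with positive integer diagonal entries. A \emph{machine} is a finite set $\mathcal R$ of rules. Its \emph{configuration graph} has vertex set $\Z^4$ and, for all $r\in\mathcal R$ and $k\in\Z^4$, an edge labeled $r$ from $a_r+A_rk$ to $b_r+B_rk$. The reversed edge is labeled $r^{-1}$. A word labels at most one path from a given vertex. The reduced words labeling closed paths at $0$ form a subgroup $\Lambda$ of $F=\Fr(\mathcal R)$.

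\begin{prop}
\label{p:machine}
Let $S$ be finite and let $W$ be a recursively enumerable set of words in $S^{\pm1}$. There are a machine $\mathcal R$ and a homomorphism $\ell\colon F\to\Fr(S)$ such that $\ell(\Lambda)=\langle W\rangle$. Moreover, the vertex set of the component of $0$ in the configuration graph is decidable.
\end{prop}

\begin{proof}
We first build a stack program. Its configurations are tuples of words over a finite alphabet. An instruction $(u_i)_i\to(u_i')_i$ moves each configuration of the form $(u_iy_i)_i$ to $(u_i'y_i)_i$. The state is stored as a one-letter word in the initial coordinate. We write $\eps$ for the empty word and $\#$ for a bottom marker.

Two stacks can simulate a Turing machine tape. So there is a finite nondeterministic program on triples (state, first stack, second stack) for which the configurations in the final state $q_f$ reachable from $(q_0,\#,\#)$ are exactly the $(q_f,w\#,\#)$ with $w\in W$. Add two new states $q_1,q_2$ and the \emph{entry instruction} $(q_f,\eps,\#)\to(q_1,\eps,\#)$. Add a fourth coordinate, the \emph{history}, and let every instruction introduced so far push its own name onto the history. We call these instructions \emph{recording}. Finally, add the following instructions, which leave the history untouched; here $\sigma\in S^{\pm1}$.
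\begin{equation}
\label{e:cycle}
\begin{aligned}
(q_1,\sigma,\eps)&\to(q_1,\eps,\sigma), &\qquad (q_1,\#,\eps)&\to(q_2,\#,\eps),\\
(q_2,\eps,\sigma)&\to(q_2,\sigma,\eps), & (q_2,\eps,\#)&\to(q_1,\eps,\#).
\end{aligned}
\end{equation}

Let $\mathcal C$ be the set of configurations reachable from $c_0=(q_0,\#,\#,\eps)$, and let $\mathcal C_0$ consist of those reachable by recording moves alone. An element of $\mathcal C_0$ is determined by its history, so the recording moves make $\mathcal C_0$ a tree. Its vertices in state $q_1$ have the form $(q_1,w\#,\#,h)$ with $w\in W$, and every $w\in W$ occurs. From such a vertex only the instructions \eqref{e:cycle} apply. They run deterministically around a cycle, carrying $w$ to the second stack and back. Thus $\mathcal C$ is a tree with disjoint cycles attached.

We claim that every move ending at some $c\in\mathcal C$ is an edge of this graph. Instructions are injective, so it suffices to identify the instruction used. A recording instruction ending at $c$ must be the one named on top of the history of $c$. If $c\in\mathcal C_0$, it gives the tree edge into $c$. If $c\notin\mathcal C_0$, it is the entry instruction. This cannot end at $c$, because the attaching vertex is the only vertex of its cycle in state $q_1$ with $\#$ on top of the second stack. If an instruction from \eqref{e:cycle} ends at $c$, then $c$ lies on a cycle. The instruction is determined by the state and the top letters of $c$, so it gives the cycle edge into $c$. This proves the claim.

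Identify the alphabet with the digits $1,\ldots,m-1$, and put $\nu(y_0y_1\cdots)=\sum y_im^i$. Then $\nu(uy)=\nu(u)+m^{|u|}\nu(y)$. As no digit is zero, $\nu$ is injective, and $\nu(z)\equiv\nu(u)\pmod{m^{|u|}}$ holds only if $u$ is a prefix of $z$. Encode a configuration $c$ by $\nu(c)-\nu(c_0)\in\Z^4$, and encode an instruction $(u_i)\to(u'_i)$ by the rule
\[
a=(\nu(u_i))_i-\nu(c_0),\quad A=\operatorname{diag}(m^{|u_i|}),\quad
b=(\nu(u'_i))_i-\nu(c_0),\quad B=\operatorname{diag}(m^{|u'_i|}).
\]
The edges at the code of $c$ correspond exactly to the moves starting or ending at $c$. By the claim, the component of $0$ is a copy of $\mathcal C$.

Set $\ell(r)=\sigma$ if $r$ encodes $(q_1,\sigma,\eps)\to(q_1,\eps,\sigma)$, and $\ell(r)=1$ for all other rules. Tree edges are mapped to $1$, and the cycle at $(q_1,w\#,\#,h)$ is mapped to $w$. Hence $\ell(\Lambda)=\langle W\rangle$. To decide whether a configuration lies in $\mathcal C$, replay its history from $c_0$ and, if the state $q_1$ is reached, list the attached cycle.
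\end{proof}

We write the elements of $\Z^4$ multiplicatively as $x^v$. The \emph{group of the machine} is the finitely presented torsion-free HNN extension
\[
M=\big\langle \Z^4,\ \mathcal R\ \big|\ r^{-1}x^{A_rk}r=x^{B_rk},\ r\in\mathcal R,\ k\in\Z^4\big\rangle .
\]
Killing $\Z^4$ shows that $F=\Fr(\mathcal R)$ is a subgroup of $M$ and gives a retraction $\eta\colon M\to F$. There is an automorphism $\theta$ of $M$ that fixes $\Z^4$ pointwise and sends $r$ to $x^{a_r}rx^{-b_r}$. Put $H=\theta(F)$. Since $\eta\theta=\eta$, the map $\theta\eta$ is a retraction of $M$ onto $H$.

\begin{lem}
\label{l:paths}
A reduced word $w\in F$ labels a path from $u$ to $v$ in the configuration graph if and only if $\theta(w)^{-1}x^uw=x^v$. Consequently, $F\cap H=\Lambda$.
\end{lem}

\begin{proof}
The word $\theta(r)^{-1}x^ur=x^{b_r}r^{-1}x^{u-a_r}r$ contains a pinch exactly when $u=a_r+A_rk$ for some $k$, and it then equals $x^{b_r+B_rk}$. The symmetric statement holds for $r^{-1}$. Since $w$ is reduced, the only possible pinch in $\theta(w)^{-1}x^uw$ is the middle one. The first assertion follows from Britton's lemma by induction on $|w|$. In particular $\Lambda=\{w\in F\mid\theta(w)=w\}$. Finally, if $w=\theta(w')$ with $w,w'\in F$, then applying $\eta$ gives $w=w'$.
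\end{proof}

\section{Coamenable retracts}
\label{s:retracts}

Fix a machine, with the groups $M$, $F$, $H$ and $\Lambda$ as above. The retraction $\eta$ maps $H$ onto all of $F$, so it forgets the intersection in which the relators are stored. We need a retraction that respects this intersection.

\subsection{A retraction in the group of the machine}

Let $\pi$ be the action of $M$ on $\Q^4$ in which $x^v$ is the translation by $v$ and $r$ is the linear map $A_rB_r^{-1}$. Let $\deg\colon M\to\Z$ send $\Z^4$ to $0$ and each rule to $1$. Put
\[
N=\ker\pi\cap\ker(\pi\theta^{-1})\cap\ker(\deg).
\]
The matrices are diagonal, so $M/N$ is metabelian. The groups $\pi(F)$ and $\pi\theta^{-1}(H)$ fix the origin, while $\pi(x^v)=\pi\theta^{-1}(x^v)$ is the translation by $v$. Therefore
\begin{equation}
\label{e:star}
\text{if $g\in F\cup H$ and $g\equiv x^v \pmod N$, then $v=0$.}
\end{equation}

Let $T$ be the Bass--Serre tree of $M$, and let $o$ be the vertex corresponding to $\Z^4$. By \eqref{e:star} with $g=1$, the group $N$ acts freely on $T$. So $N$ is free, and \emph{$M$ has the Haagerup property} by (H2).

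The group $M/N$ acts on the graph $Y=N\backslash T$. This graph has no loop edges, since $\deg$ changes by $\pm1$ along each edge. Let $\bar o$ be the image of $o$. For $g\in M$, let $p_g$ be the image in $Y$ of the geodesic from $o$ to $go$. Writing $\simeq$ for equality up to backtracks, we have
\[
p_{gg'}\simeq p_g\cdot gp_{g'}.
\]
The vertices $ro$ and $\theta(r)o$ are adjacent to $o$. Hence the orbits $Fo$ and $Ho$ are the vertex sets of subtrees $T_F$ and $T_H$. Let $Y_F$ and $Y_H$ be their images in $Y$.

\begin{lem}
\label{l:lift}
Let $P$ be $F$ or $H$. If a path in $Y_P$ starts at $\bar o$, then its lift starting at $o$ lies in $T_P$.
\end{lem}

\begin{proof}
Let $g,g'\in P$ satisfy $g\bar o=g'\bar o$. Then $g^{-1}g'\in N\Z^4$, so $g'g^{-1}\in N\cap P$ by \eqref{e:star}. This element preserves $T_P$ and acts trivially on $Y$. Thus the edges of $T_P$ at $go$ and at $g'o$ have the same images. It follows that every edge of $Y_P$ at $g\bar o$ lifts to an edge of $T_P$ at $go$.
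\end{proof}

\begin{prop}[Retraction respecting the intersection]
\label{p:retraction}
There are a normal subgroup $M^0$ of $M$ with amenable quotient, and a retraction $\rho\colon M^0F\to F$, such that $\rho(M^0F\cap H)\subseteq F\cap H$.
\end{prop}

\begin{proof}
Let $E$ be a set of unoriented edges of $Y$, let $p=e_1\cdots e_n$ be a path in $Y$, and let $y$ be any vertex. Place a marker at $y$ and go through $e_1,\ldots,e_n$ in order. If $e_i\in E$ and the marker is at either endpoint of $e_i$, the marker crosses $e_i$. Otherwise it stays where it is. Denote the path of the marker by $p^E(y)$. Sending $y$ to the final position defines a permutation $\sigma_E(p)$ of the vertices of $Y$, namely the product of the transpositions given by those $e_i$ that lie in $E$. The following properties are immediate.
\begin{enumerate}
\item[(a)] The path $p^E(y)$ uses only edges that lie both in $E$ and in $p$. If $p$ lies in $E$ and starts at $y$, then $p^E(y)=p$.
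\item[(b)] We have $(pq)^E(y)=p^E(y)\cdot q^E(y')$, where $y'$ is the end of $p^E(y)$. If $p\simeq q$, then $p^E(y)\simeq q^E(y)$.
\item[(c)] For $g\in M$ we have $(gp)^{gE}(gy)=g\,p^E(y)$.
\end{enumerate}

\smallskip\noindent\emph{The subgroup $M^0$.}
By (b), for each $E$ the permutations $\sigma_E(p_n)$, $n\in N$, define a right action of $N$. Let $M^0$ be the intersection of the kernels of these actions over all $E$. For $g\in M$ and $n\in N$ we have $p_{gng^{-1}}\simeq p_g\cdot gp_n\cdot p_g^{-1}$. So (b) and (c) show that $M^0$ is normal in $M$.

Given finitely many elements $n\in N$, their paths $p_n$ lie in a finite subgraph $Y_0$. On the subgroup they generate, the action associated with $E$ depends only on $E\cap Y_0$ and moves only vertices of $Y_0$. Hence $N/M^0$ is locally finite, and $M/M^0$ is amenable.

\smallskip\noindent\emph{The retraction.}
From now on $E$ is the edge set of $Y_F$. For $g\in M^0F$ put $q_g=p_g^E(\bar o)$. Write $g=nw$ with $n\in M^0$ and $w\in F$, so that $p_g\simeq p_np_w$. After $p_n$ the marker is back at $\bar o$, and by (a) it then follows $p_w$. Thus $q_g$ is a path in $Y_F$ from $\bar o$ to $w\bar o=g\bar o$. By Lemma~\ref{l:lift}, its lift from $o$ ends at $\rho(g)o$ for some $\rho(g)\in F$. By \eqref{e:star} this element is unique and congruent to $w$ modulo $N$. So
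\begin{equation}
\label{e:cong}
\rho(g)\equiv g\pmod N .
\end{equation}
By (a), $\rho$ is the identity on $F$.

Let $g,g'\in M^0F$. As $g$ preserves $Y_F$, properties (b) and (c) give $q_{gg'}\simeq q_g\cdot gq_{g'}$. By \eqref{e:cong}, the lift of $gq_{g'}$ from $\rho(g)o$ is the $\rho(g)$--translate of the lift of $q_{g'}$ from $o$. Therefore $\rho(gg')=\rho(g)\rho(g')$.

\smallskip\noindent\emph{The intersection.}
Let $g\in M^0F\cap H$. Then $p_g$ lies in $Y_H$, and by (a) so does $q_g$. By Lemma~\ref{l:lift} we have $\rho(g)=hx^v$ for some $h\in H$ and $v\in\Z^4$. By \eqref{e:cong}, the element $h^{-1}g$ of $H$ is congruent to $x^v$. So $v=0$ by \eqref{e:star}, and $\rho(g)\in H$.
\end{proof}

\subsection{The finite presentation}

We use below the case of Theorem~\ref{t:rope} in which $G$ is trivial. The proof of that theorem in Section~\ref{s:Haa} does not depend on the present section.

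\begin{proof}[Proof of Theorem~\ref{t:encode}]
Let $G=\langle S\mid W\rangle$, with $S$ finite and $W$ recursively enumerable. Take the machine and the map $\ell$ given by Proposition~\ref{p:machine}, and put
\[
K=\langle M,\ t\mid [t,h]=1,\ h\in H\rangle=\Fr(M/H)\rtimes M .
\]
Here the basis element corresponding to $gH$ is $t_{gH}=gtg^{-1}$. The group $K$ is torsion-free, and it is finitely presented because $H$ is finitely generated. Since $M$ has the Haagerup property and $H$ is a retract of $M$, Theorem~\ref{t:rope} shows that $K$ has the Haagerup property.

Let $L=\langle F,t\rangle=\Fr(FH/H)\rtimes F$. By Lemma~\ref{l:paths} the $F$--set $FH/H$ is isomorphic to $F/\Lambda$, so
\begin{equation}
\label{e:L}
L=\langle F,\ t\mid [t,w]=1,\ w\in\Lambda\rangle .
\end{equation}
Let $D$ be the subgroup of index two in $L$ formed by the elements with even exponent sum in $t$. It is generated by $t^2$ and the elements $r$ and $trt^{-1}$, for $r\in\mathcal R$.

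\smallskip\noindent\emph{$D$ is a coamenable retract.}
Take $M^0$ and $\rho$ from Proposition~\ref{p:retraction}, and put $K^1=\Fr(M/H)\rtimes M^0$. Extend $\rho$ to $K^1L=\Fr(M/H)\rtimes M^0F$ by sending $t_{gH}$ to $t_{\rho(g)H}$ for $g\in M^0F$, and all other basis elements to $1$. This is well defined precisely because $\rho(M^0F\cap H)\subseteq H$. It is compatible with conjugation by $M^0F$, so it is a retraction of $K^1L$ onto $L$.

Let $K^0$ be generated by the squares of the elements of $K^1$. It is normal in $K$. The quotient $K/K^0$ is amenable, since $K^1/K^0$ is abelian and $K/K^1=M/M^0$. Squares in $L$ belong to $D$, so $\rho$ restricts to a retraction $K^0D\to D$.

\smallskip\noindent\emph{The homomorphism $\varphi$.}
The image of $\ell(\Lambda)$ in $G$ is trivial. By \eqref{e:L} there is a homomorphism $L\to(G\times G)\rtimes\Z/2$ sending $r$ to $(\ell(r),1)$ and $t$ to the involution exchanging the factors. It maps $D$ into $G\times G$. Let $\varphi\colon D\to G$ be its first coordinate. Then $\varphi(r)=\ell(r)$ and $\varphi(trt^{-1})=\varphi(t^2)=1$.

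\smallskip\noindent\emph{Finitely many relations suffice.}
Let $\Gamma'$ be obtained from a finite presentation of $K$ by adding the generators $S\cup\{s\}$, the relations saying that $S$ commutes with the generators of $K$, and the relations
\[
srs^{-1}=r\,\ell(r),\qquad [s,trt^{-1}]=1\quad(r\in\mathcal R),\qquad [s,t^2]=1 .
\]
All these relations hold in $\Gamma(K,D,\varphi)$. Conversely, let $w\in\Lambda$. In $\Gamma'$ we have $sws^{-1}=w\,\ell(w)$. Since $w\in H$, we also have $w=twt^{-1}$, so $w$ commutes with $s$. Hence $\ell(w)=1$ in $\Gamma'$. As $\ell(\Lambda)\supseteq W$, we obtain a homomorphism $K\times G\to\Gamma'$. The homomorphisms $d\mapsto sds^{-1}$ and $d\mapsto d\varphi(d)$ from $D$ to $\Gamma'$ agree on generators, so they coincide. Thus all the relations of \eqref{e:rope} hold in $\Gamma'$, and $\Gamma(K,D,\varphi)\cong\Gamma'$.
\end{proof}

\section{Haagerup property}
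\label{s:Haa}

\subsection{Gluing Hilbert spaces}

For an amalgamated product, the next statement is due to Gal \cite[Section 5]{Gal}. We need it for graphs containing cycles, so we give a proof.

\begin{prop}
\label{p:glue}
Let $\Pi$ be the fundamental group of a finite connected graph of groups. Suppose that each vertex group $P_v$ acts properly on a Hilbert space, with displacement function $\psi_v$. Suppose that for each edge, with monomorphisms $i\colon C\to P_v$ and $i'\colon C\to P_{v'}$,
\begin{enumerate}
\item[(i)] $\psi_v\circ i=\psi_{v'}\circ i'$;
\item[(ii)] the subgroups $i(C)$ and $i'(C)$ are flat.
\end{enumerate}
Then $\Pi$ has the Haagerup property.
\end{prop}

\begin{proof}
By (i), the map $i(c)o_v\mapsto i'(c)o_{v'}$ is an isometry of orbits. It extends to a $C$--equivariant affine isometry of their closed affine hulls. Taking translates by $\Pi$, we obtain the following $\Pi$--equivariant system over the Bass--Serre tree $\mathcal T$. Each vertex $u$ carries an affine Hilbert space $V_u$ with a subset $O_u$, a copy of the orbit of the base point. Each edge $e$ carries an affine Hilbert space $V_e$ with a subset $O_e$, a copy of the orbit under the edge group. For both endpoints $u$ of $e$, the space $V_e$ is identified with a closed affine subspace of $V_u$, in such a way that $O_e\subseteq O_u$.

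\smallskip\noindent\emph{The kernel.}
Let $x\in V_u$ and $y\in V_{u'}$, and let $u=u_0,e_1,u_1,\ldots,e_n,u_n=u'$ be the geodesic in $\mathcal T$. Put $x_0=x$. Let $x_k$ be the orthogonal projection of $x_{k-1}\in V_{u_{k-1}}$ to $V_{e_k}$, which is also a point of $V_{u_k}$. Define
\[
\kappa(x,y)=\sum_{k=1}^n\|x_{k-1}-x_k\|^2+\|x_n-y\|^2 .
\]
This is a $\Pi$--invariant kernel on $\bigsqcup_uV_u$. We show by induction that over each finite subtree it has the form $\|f(x)-f(y)\|^2$, for a map $f$ into a Hilbert space $\mathcal H$.

This is clear for one vertex. Attach a new leaf $u$ by an edge $e$. Let $\operatorname{pr}\colon V_u\to V_e$ be the orthogonal projection, and let $V_e^\perp$ be the space of vectors of $V_u$ orthogonal to $V_e$. Replace $\mathcal H$ by $\mathcal H\oplus V_e^\perp$ and put $f(x)=(f(\operatorname{pr}x),x-\operatorname{pr}x)$ for $x\in V_u$. This map is isometric on $V_u$. For $x\in V_u$ and $y$ over the old subtree we have
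\[
\kappa(x,y)=\|x-\operatorname{pr}x\|^2+\kappa(\operatorname{pr}x,y),\qquad
\kappa(y,x)=\kappa(y,\operatorname{pr}x)+\|x-\operatorname{pr}x\|^2 .
\]
The first equality is the definition. The second is Pythagoras' theorem, applied in the spaces at both ends of $e$. Both right-hand sides equal $\|f(x)-f(y)\|^2$, which completes the induction. So $\kappa$ is conditionally negative definite, and $\sqrt\kappa$ is a pseudo-metric.

\smallskip\noindent\emph{Properness.}
We claim that, given $x\in O_u$, $n$ and $R$, there are only finitely many pairs $(u',y)$ with $d_{\mathcal T}(u,u')=n$, $y\in O_{u'}$ and $\sqrt{\kappa(x,y)}\leqslant R$. For $n=0$ this is properness of the vertex actions.

Let $n>0$, and let $e$ be the first edge from $u$ towards $u'$. By the definition of $\kappa$, the point $x$ is within $R$ of $V_e$. By (ii) and finiteness of the graph of groups, $x$ is within $R'$ of some $x'\in O_e$, where $R'$ depends only on $R$. There are finitely many points $x'\in O_u$ within $R'$ of $x$. Each of them belongs to $O_e$ for only finitely many edges $e$ at $u$. Indeed, these sets $O_e$ have the form $gCo_v$, for cosets $gC$ of finitely many subgroups of $P_v$, and only finitely many elements of $P_v$ send $o_v$ to $x'$. Hence there are finitely many possible pairs $(e,x')$. Regard $x'$ as a point over the other end of $e$. Then $\sqrt{\kappa(x',y)}\leqslant R+R'$, and the claim follows by induction.

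The metric of a tree is conditionally negative definite, and a point $x\in O_u$ has finite stabilizer in $\Pi$. So $(g,h)\mapsto\kappa(gx,hx)+d_{\mathcal T}(gu,hu)$ is an invariant conditionally negative definite kernel on $\Pi$, and it is proper by the claim.
\end{proof}

\subsection{The rope trick}

For a product action of $K\times G$, the element $(d,\varphi(d))$ is in general displaced more than $(d,1)$. So condition (i) fails for the splitting \eqref{e:rope}. We correct this by passing to a cover and letting the action vary from vertex to vertex.

\begin{proof}[Proof of Theorem~\ref{t:rope}]
Write $\Gamma=\Gamma(K,D,\varphi)$ and $Q=K\times G$. Let $K^0$ be normal in $K$ with amenable quotient, and let $\rho\colon K^0D\to D$ be a retraction.

\smallskip\noindent\emph{Step 1: the edge groups become equalizers.}
Let $\Gamma^0$ be the kernel of the homomorphism $\Gamma\to K/K^0$ that kills $G$ and $s$. It acts transitively on the vertices of the Bass--Serre tree of $\Gamma$, with stabilizer $P=K^0\times G$. Its orbits of edges correspond to the cosets in $K/K^0D$. Choose coset representatives $k_j$, and put $s_j=k_jsk_j^{-1}$ and $D_j=K^0\cap k_jDk_j^{-1}$. Define homomorphisms $\rho_j\colon K^0\to K$ and $\varphi_j\colon K^0\to G$ by
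\[
\rho_j(k)=k_j\,\rho(k_j^{-1}kk_j)\,k_j^{-1},\qquad \varphi_j(k)=\varphi\big(\rho(k_j^{-1}kk_j)\big).
\]
By Bass--Serre theory, $\Gamma^0$ is the HNN extension of $P$ with stable letters $s_j$ and relations
\[
s_j(d,1)s_j^{-1}=(d,\varphi_j(d)),\qquad d\in D_j .
\]
Let $C_j=D_j\times1$ and $C_j'=s_jC_js_j^{-1}$ be the associated subgroups. Define $\beta_j,\beta_j'\colon P\to Q$ by
\[
\beta_j(k,g)=(\rho_j(k),1),\qquad\beta_j'(k,g)=(\rho_j(k),\varphi_j(k)).
\]
Since $D_j=\{k\in K^0\mid\rho_j(k)=k\}$, we have
\begin{equation}
\label{e:eq}
C_j=\{a\in P\mid\beta_j(a)=a\},\qquad C'_j=\{a\in P\mid\beta'_j(a)=a\}.
\end{equation}

\smallskip\noindent\emph{Step 2: reduction to a finite grid.}
By (H2) it suffices to treat $\Gamma^0$. By (H1) it suffices to treat the HNN extension $\Gamma_J$ of $P$ with stable letters $s_j$, $j\in J$, for each finite set $J$ of indices. By (H2) again, we may pass to the kernel of the homomorphism $\Gamma_J\to\Z^J$ that kills $P$ and sends $s_j$ to the basis vector $e_j$.

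This kernel is the fundamental group of the graph of groups pulled back to the standard Cayley graph of $\Z^J$. Every vertex group is $P$. For $d\in D_j$, the edge from $z$ to $z+e_j$ identifies $(d,\varphi_j(d))$ at $z$ with $(d,1)$ at $z+e_j$. By (H1), it remains to treat, for each $m\geqslant1$, the finite subgraph of groups spanned by the vertices $z$ with $|z_i|<m$ for all $i\in J$.

\smallskip\noindent\emph{Step 3: the actions.}
Fix a proper action of $Q$ on a Hilbert space $U$, with displacement function $\psi$. At the vertex $z$, let $P$ act on a direct sum of copies of $U$: on one copy through the inclusion $P\to Q$, and, for each $i\in J$, on $m-z_i$ copies through $\beta_i$ and on $m+z_i$ copies through $\beta_i'$. The displacement function is
\[
\psi_z(a)=\psi(a)+\sum_{i\in J}\Big((m-z_i)\,\psi(\beta_i(a))+(m+z_i)\,\psi(\beta_i'(a))\Big).
\]
The action is proper because of the first summand. All the multiplicities are positive, so each $C_j$ and $C_j'$ is flat by \eqref{e:eq} and Lemma~\ref{l:equalizer}.

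Let $d\in D_j$, $c=(d,1)$ and $c'=(d,\varphi_j(d))$. The maps $\beta_i$ and $\beta_i'$ depend only on the first coordinate, so each of them takes the same value at $c$ and at $c'$. Moreover $\beta_j(c)=c$ and $\beta'_j(c)=c'$. Therefore
\[
\psi_{z+e_j}(c)-\psi_z(c')=\psi(c)-\psi(c')-\psi(\beta_j(c))+\psi(\beta_j'(c))=0 .
\]
Both hypotheses of Proposition~\ref{p:glue} hold, and the theorem follows.
\end{proof}

\subsection{The embedding}

\begin{proof}[Proof of Main Theorem]
If $G$ is finitely generated, take $K$, $D$ and $\varphi$ from Theorem~\ref{t:encode}. The group $\Gamma=\Gamma(K,D,\varphi)$ contains $G$, is finitely presented, and has the Haagerup property by Theorem~\ref{t:rope}.

In general, let $G$ be recursively presented on generators $g_i$, $i\in\Z$. Let $D_1$ be the normal closure of $b$ in $K_1=\Fr(\{a,b\})$. It is free on the elements $b_i=a^iba^{-i}$, and it is a coamenable retract because $K_1/D_1\cong\Z$. Put $\varphi_1(b_i)=g_i$. By Theorem~\ref{t:rope}, the overgroup $G_1=\Gamma(K_1,D_1,\varphi_1)$ of $G$ has the Haagerup property. Eliminating the generators $g_i=b_i^{-1}sb_is^{-1}$ gives a recursive presentation of $G_1$ on $a,b,s$. Now apply the first case to $G_1$.

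Conversely, a finitely generated subgroup of a finitely presented group is recursively presented, and the Haagerup property passes to subgroups.
\end{proof}

Corollary~\ref{c:universal} follows by applying Main Theorem to the direct sum of the groups listed in Section~\ref{s:prelim}.

\begin{prop}
\label{p:extra}
Every finite subgroup of the group $\Gamma$ constructed above is conjugate into $G$. If $G$ is finitely generated and has solvable word problem, then $\Gamma$ has solvable word problem.
\end{prop}

\begin{proof}
A finite subgroup of an HNN extension is conjugate into the base group. Since $K$ and $K_1$ are torsion-free, the first assertion follows.

By Britton's lemma, the word problem in $M$ and membership in $\Z^4$ are decidable. So is membership in the retracts $F$ and $H$. We show that membership in $HF$, and hence in $FH$, is decidable.

Suppose that $g=\theta(y)^{-1}w$, with $y,w\in F$ reduced. Remove the longest common prefix of $y$ and $w$ that labels a path from $0$ in the configuration graph, and let $v$ be the end of this path. Lemma~\ref{l:paths} gives $g=\theta(y')^{-1}x^vw'$, where $y'$ and $w'$ are the remaining suffixes. By maximality of the prefix, this expression has no pinch. So $|y'|+|w'|$ is at most the number $n$ of stable letters in any given word for $g$. Conversely, every element $\theta(y')^{-1}x^vw'$ with $v$ in the component of $0$ lies in $HF$. It therefore suffices to test, for the finitely many pairs with $|y'|+|w'|\leqslant n$, whether $\theta(y')gw'^{-1}=x^v$ for some $v$ in the component of $0$. This is possible by Proposition~\ref{p:machine}.

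Consequently, in $K=\Fr(M/H)\rtimes M$ we can solve the word problem and decide membership in $L=\Fr(FH/H)\rtimes F$ and in $D$. The map $\varphi$ is computed by searching for an expression in the generators of $D$. Thus membership in both associated subgroups of \eqref{e:rope} is decidable, and Britton's lemma solves the word problem in $\Gamma$.
\end{proof}

\subsection{A non-exact example}

For Corollary~\ref{c:nonexact} we need a recursively presented non-exact group with the Haagerup property. The construction is that of \cite{AO2,Osa}. We go through it only to check that the choices can be made effectively.

Let $(\Delta_n)$ be finite connected graphs with a reduced labeling by a finite alphabet. They define the group whose relators are the labels of their cycles. A \emph{piece} is a reduced path whose label also occurs at a place not related to it by an isomorphism of labeled graphs. A \emph{wall} of $\Delta_n$ is a set of edges whose removal leaves exactly two components. The following is \cite[Theorem 1.2]{AO2}, with the lacunary walling condition \cite[Definition 4.1]{AO2} written out; compare \cite[Theorems 5.6 and 6.2]{Osa}.

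\begin{thm}[Arzhantseva--Osajda]
\label{t:AO}
For every $\delta\in(0,1)$ there is $\eps>0$ with the following property. Suppose that all vertex degrees in the graphs $\Delta_n$ are at least $3$, that their edges are partitioned into walls, and that
\begin{enumerate}
\item[(a)] distinct edges $e,e'$ of a wall of $\Delta_n$ satisfy $d(e,e')+1\geqslant\frac12\girth\Delta_n$;
\item[(b)] in each geodesic $\gamma$ of $\Delta_n$, at most $\delta|\gamma|$ edges lie in walls meeting $\gamma$ more than once;
\item[(c)] the pieces in $\Delta_n$ are shorter than some number $p_n$, where both $p_n$ and the number of edges in any ball of radius $p_n$ are at most $\eps\girth\Delta_n$.
\end{enumerate}
If $\girth\Delta_n\to\infty$, then the group defined by $(\Delta_n)$ has the Haagerup property and is not exact.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{c:nonexact}]
The matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ freely generate a subgroup of finite index in $SL_2(\Z)$. Let $X_j$ be the $4$--regular Cayley graph of its reduction modulo $3^j$. Matrix entries grow at most exponentially in word length, so $\girth X_j$ grows at least linearly in $j$. By Selberg's theorem the graphs $X_j$ are expanders \cite{Lub}, so $\diam X_j=O(j)$. Thus $\diam X_j\leqslant c\girth X_j$ for a constant $c$. Put $\delta=2c/(2c+1)$, and fix a rational $\eps$ as in Theorem~\ref{t:AO}.

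By \cite[Theorem 2.7 and Remark 2.8]{Osa}, a computable subsequence $\Theta_n=X_{j_n}$ has a computable reduced labeling by a finite alphabet with the following property: the label of a reduced path of length at least $\frac16\girth\Theta_n$ in $\Theta_n$ occurs on no other path in the sequence. Put $p_n=\girth\Theta_n$. Let $\Theta_n'$ be the first $X_j$ with $j\geqslant j_n$ and $\eps\girth X_j\geqslant4^{p_n+1}$, and let $\Delta_n$ be the $\Z/2$--homology cover of $\Theta'_n$. Then $\Delta_n$ is a regular cover of $\Theta_n$, and we pull the labeling back to it. The labeled sequence $(\Delta_n)$ is computable, so it defines a recursively presented group. Since $\Theta'_n$ has no separating edge, the preimages of its edges are walls of $\Delta_n$ \cite{AGS}.

Two occurrences of the label of a reduced path of length $p_n$ in $\Delta_n$ project to the same path of $\Theta_n$, so they differ by a deck transformation. This gives (c). Distinct lifts $e,e'$ of an edge of $\Theta_n'$ satisfy $d(e,e')+1\geqslant\girth\Theta'_n$. A cycle of $\Theta_n'$ traversed twice lifts to a closed path, so $\girth\Delta_n\leqslant2\girth\Theta_n'$. This gives (a).

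For (b), project a geodesic $\gamma$ to $\Theta'_n$, and let $O$ be the set of edges traversed an odd number of times. Any path with the same endpoints and the same set $O$ lifts to a path joining the ends of $\gamma$. No edge is traversed three or more times, for otherwise we could delete two traversals and take an Euler trail of the remaining connected multigraph. So exactly $|O|$ edges of $\gamma$ lie in walls meeting $\gamma$ once. The set $O$ decomposes into a path between the projected endpoints and at most $|O|/\girth\Theta_n'$ cycles. Each cycle can be visited by a detour adding at most $2\diam\Theta_n'$ further edges. Hence $|\gamma|\leqslant(1+2c)|O|$, which is (b).

By Theorem~\ref{t:AO}, our recursively presented group has the Haagerup property and is not exact. Main Theorem embeds it into a finitely presented group with the Haagerup property. The latter is not exact, because exactness passes to subgroups.
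\end{proof}

\section{Final remarks --- relations to earlier work}
\label{s:final}

The extension \eqref{e:rope} and the way it eliminates infinitely many relators are due to Higman \cite{Hig}. Simulating a computation by affine maps between cosets of lattices is the idea of Aanderaa and Cohen \cite{AC}, and keeping a history is the usual device of reversible computation \cite{Ben}. The marker in Proposition~\ref{p:retraction} is a form of the canonical completion and retraction of Haglund and Wise \cite{HW}, which goes back to M.~Hall's theorem on free groups. We apply it to all subgraphs of an infinite graph at once. The quotient is then locally finite, which is enough for (H2).

Gal \cite{Gal} introduced the gluing of affine actions along invariant subspaces. Following \cite[Chapter 6]{CCJJV}, he also treated certain HNN extensions over subgroups of finite index by passing to an infinite cyclic cover. His criterion requires matching actions with flat edge groups to be given. The proof of Theorem~\ref{t:rope} constructs such actions from an arbitrary proper action of $K\times G$. For $K=D=G$ and $\varphi=\mathrm{id}$, it shows that $(G*\Z)\rtimes G$ has the Haagerup property whenever $G$ does, where $G$ acts by multiplying the generator of $\Z$ and fixes the free factor $G$. When $G$ is free of rank two, this is the Formanek--Procesi group, for which the result is due to Gautero \cite{Gau}.

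The groups of \cite{AO,AO2,Osa} act properly on spaces with walls, and our embedding does not preserve this stronger property. A recording rule conjugates a generator of $\Z^4$ to its $m$-th power, so $\Gamma$ has a distorted cyclic subgroup. By \cite{Hag}, it cannot act properly on a CAT(0) cube complex. We leave open whether every recursively presented group acting properly on a space with walls embeds into a finitely presented group with such an action.

\end{document}
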